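\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Monotone Formulas for\\ Exact and Approximate Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study monotone formulas that accept bipartite graphs on $n+n$ vertices with a perfect matching and reject those with no matching of more than $\ell$ edges. For every $\ell<n$, we determine the minimum size up to a polynomial factor and the minimum depth up to an additive $O(\log n)$. In particular, bipartite perfect matching has monotone depth $n\pm O(\log n)$, so the formula given by Hall's theorem is essentially optimal. We also show that approximating the matching number of an arbitrary $N$-vertex graph within a factor $K$ has monotone depth $\Theta(N/K^2+\log N)$.
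\end{abstract}

\section{Introduction}

Hall's theorem expresses bipartite perfect matching as a conjunction of $2^n-1$ threshold conditions, and so gives a monotone formula of size $2^n n^{O(1)}$. Two basic questions about this formula have remained unanswered. Can the base $2$ be lowered? And how much can be saved if the formula only has to reject graphs whose matchings all have at most $\ell$ edges? Earlier work gives the following.
\begin{itemize}
\item For the exact problem, $\ell=n-1$, Raz and Wigderson \cite{RW} proved that monotone depth $\Omega(n)$ and monotone formula size $2^{\Omega(n)}$ are necessary. Their proof leaves the constant in the exponent undetermined.
\item For monotone circuits, Razborov's bound $n^{\Omega(\log n)}$ \cite{Raz85} was raised to $2^{n^{1/3-o(1)}}$ by Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov \cite{CGRSS}.
\item A more recent circuit bound, which to our knowledge is due to Rao, has the form $2^{\Omega(\ell/\sqrt n)}$ and covers the approximate problem. See \cite{And,Kar} for its use.
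\item In the monotone arithmetic model, the exact circuit complexity of the permanent was found by Jerrum and Snir \cite{JS}. That model requires a prescribed polynomial, and the bound does not transfer to Boolean formulas.
\end{itemize}

The approximate problem is out of reach of the method of \cite{RW}, which bounds the \emph{randomized} complexity of the Karchmer--Wigderson game \cite{KW}. In this game one player holds a perfect matching, the other holds a vertex cover of size $\ell$, and they must find an uncovered edge of the matching. If $\ell\le 0.99n$, a random edge of the matching succeeds with constant probability, so $O(\log n)$ bits suffice for a randomized protocol. For $\ell=n/2$, say, the best formula lower bound we know of is the circuit bound $2^{\Omega(\sqrt n)}$.

This paper answers both questions. The upper bound keeps only a covering family of Hall's conditions. The lower bound weights the game by a signed matrix that lies in a single irreducible representation of the symmetric group. There is one such matrix for each level $s$. For a suitable level, the resulting bound equals the size of the covering family up to a polynomial factor.

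The outer frame of the lower bound is known. Spectral forms of Khrapchenko's bound \cite{Khr} are due to Koutsoupias \cite{Kou} and to Laplante, Lee and Szegedy \cite{LLS}, and signed weights were introduced by H{\o}yer, Lee and \v{S}palek \cite{HLS}. Testing a matrix only against the rectangles of the monotone game follows Razborov's rank method \cite{Raz90}, developed further by Pitassi and Robere \cite{PR}. Our kernels are the zonal functions of the Johnson scheme \cite{Del}, and representations of the symmetric group have been used to build quantum adversary matrices, for example in \cite{BR}. What is new is the choice of weights for the matching game and the proof that it is tight for every $\ell$.

\subsection{Our Contributions}
For $0\le \ell<n$, put
\begin{equation}\label{eq:Lambda}
\Lambda(n,\ell)=\frac{n!\,(n-\ell)!}{(n-\lfloor \ell/2\rfloor)!\,(n-\lceil \ell/2\rceil)!}.
\end{equation}
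This is the reciprocal of the probability that two independent random subsets of an $n$-set, of sizes $\lfloor \ell/2\rfloor$ and $\lceil \ell/2\rceil$, are disjoint. We prove that the minimum monotone formula size is $\Lambda(n,\ell)\,n^{\pm O(1)}$ and that the minimum monotone depth is $\log\Lambda(n,\ell)\pm O(\log n)$, uniformly in $\ell$ (Theorem \ref{thm:main}). For $\ell=n-1$, this shows that the base $2$ cannot be lowered. For $\ell=n/2$, the size is $2^{(0.1225\ldots+o(1))n}$.

For arbitrary graphs on $N$ vertices, we show that separating matching number at least $k$ from matching number at most $\ell$ has monotone depth $\Theta(\ell^2/k+\log N)$ (Theorem \ref{thm:general}). It follows that the best approximation ratio available to polynomial-size monotone formulas is $\Theta(\sqrt{N/\log N})$. These results concern formula size and circuit depth. We make no new claim about the size of monotone circuits.

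\subsection{Organization}
Section \ref{sec:def} fixes the model. Section \ref{sec:kernel} constructs and analyzes the signed kernels. Section \ref{sec:bip} proves the bipartite result, extends the lower bound to switching networks, and works out two examples. Section \ref{sec:general} treats arbitrary graphs and thresholds, and Section \ref{sec:conc} lists what remains open. The calculation that selects the level is in Appendix \ref{app:level}.

\section{Problem Definition}\label{sec:def}

We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$. All implied constants are absolute. A graph is presented by one Boolean variable for each possible edge. Its matching number $\nu(G)$ is the largest number of pairwise disjoint edges in it.

A \emph{monotone formula} is a binary tree with AND and OR gates at its internal nodes and variables at its leaves. Its \emph{size} is its number of leaves, so a formula of depth $D$ has size at most $2^D$. Constants can be removed from a formula for a nonconstant function without increasing its size or depth. A monotone circuit with gates of fan-in two unfolds into a formula of the same depth, so our depth bounds also apply to such circuits.

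\begin{definition}
Let $n\ge2$ and $0\le\ell<n$. Consider monotone formulas on subgraphs $G$ of $K_{n,n}$ that accept when $\nu(G)=n$ and reject when $\nu(G)\le\ell$. Let $L(n,\ell)$ be their minimum size and $D(n,\ell)$ their minimum depth.
\end{definition}

Nothing is required when $\ell<\nu(G)<n$. Thus $L(n,\ell)$ is nondecreasing in $\ell$, and $\ell=n-1$ gives the perfect matching function.

\section{A Family of Signed Kernels}\label{sec:kernel}

In this section we fix integers $m\ge1$ and $0\le s\le b\le m/2$, and put $d=m-2b+1$. The sets $C$ and $B$ are uniformly random $b$-subsets of $[m]$, and $\sigma$ is a uniformly random permutation of $[m]$. These three objects are independent.

\begin{definition}
An \emph{$s$-pairing} is a list $P=(p_1,q_1,\dots,p_s,q_s)$ of $2s$ distinct elements of $[m]$. Its polynomial is
\[
\varphi_P=\prod_{i=1}^s (z_{p_i}-z_{q_i}).
\]
For $X\subseteq[m]$, write $\varphi(X)$ for the value of a polynomial $\varphi$ at the indicator vector of $X$. With $P$ uniformly random, the \emph{kernel of level $s$} is
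\[
h(C,B)=\E_P\big[\varphi_P(C)\varphi_P(B)\big].
\]
\end{definition}

The kernel is unchanged when one permutation is applied to both sets. Hence $h(C,B)=\eta(|C\cap B|)$ for a function $\eta$ on $\{0,\dots,b\}$. Every value in this range occurs as an intersection size, since $2b\le m$.

The value $\varphi_P(C)$ is $\pm1$ if $C$ contains exactly one element of each pair, and is $0$ otherwise. We set
\[
\gamma=\Pr[\varphi_P(C)\ne0]=2^s\frac{\binom{m-2s}{b-s}}{\binom mb},\qquad
\Delta=\binom ms-\binom m{s-1},\qquad
\beta=\gamma\,\Delta^{-3/2}.
\]

\subsection{A Spectral Bound}

Let $V$ be the real span of the polynomials $\varphi_P$, with the inner product in which the monomials are orthonormal. Permuting variables gives an orthogonal representation $\rho$ of $S_m$ on $V$. We use the following standard facts.

\begin{proposition}[\cite{James,Serre}]\label{prop:rep}
The space $V$ is the Specht module of shape $(m-s,s)$. It is absolutely irreducible and has dimension $\Delta$. Consequently:
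\begin{enumerate}
\item Every linear operator on $V$ that commutes with all $\rho(\sigma)$ is a scalar (Schur's lemma).
\item Every linear operator $F$ on $V$ satisfies $\E_\sigma[(\operatorname{tr}\rho(\sigma)F)^2]=\|F\|_{\mathrm{HS}}^2/\Delta$ (Schur orthogonality). Here $\|F\|_{\mathrm{HS}}^2$ is the sum of the squared entries of $F$ in an orthonormal basis.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:norm}
For all real functions $f(C,B)$ and $g(\sigma)$,
\[
\Big|\E\big[f(C,B)\,g(\sigma)\,h(\sigma(C),B)\big]\Big|\le\beta\sqrt{\E[f^2]\,\E[g^2]}.
\]
\end{lemma}

\begin{proof}
For a $b$-set $X$, let $v_X\in V$ be the vector with $\langle\varphi,v_X\rangle=\varphi(X)$ for all $\varphi\in V$. Then $v_{\sigma(X)}=\rho(\sigma)v_X$. The operators $\E_P[\varphi_P\varphi_P^{T}]$ and $\E_C[v_Cv_C^T]$ commute with $\rho$, so both are scalars. Since $\|\varphi_P\|^2=2^s$ and $\E_C[\varphi_P(C)^2]=\gamma$,
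\begin{equation}\label{eq:scalars}
\E_P[\varphi_P\varphi_P^T]=\frac{2^s}{\Delta}I,\qquad \E_C[v_Cv_C^T]=\frac{\gamma}{2^s}I.
\end{equation}
The first identity gives $h(C,B)=2^s\Delta^{-1}\langle v_C,v_B\rangle$. Therefore, for fixed $\sigma$,
\[
\E_{C,B}\big[f(C,B)h(\sigma(C),B)\big]=\frac{2^s}{\Delta}\operatorname{tr}\rho(\sigma)F,
\qquad F=\E_{C,B}\big[f(C,B)\,v_Cv_B^T\big].
\]
Fix an orthonormal basis of $V$. By the second identity in \eqref{eq:scalars} and the independence of $C$ and $B$, the $\Delta^2$ entries of $v_Cv_B^T$ are orthogonal functions of $(C,B)$, each of $L^2$ norm $\gamma2^{-s}$. Bessel's inequality gives $\|F\|_{\mathrm{HS}}\le\gamma2^{-s}\sqrt{\E[f^2]}$. By Proposition \ref{prop:rep}, the function $\sigma\mapsto 2^s\Delta^{-1}\operatorname{tr}\rho(\sigma)F$ then has $L^2$ norm at most $\gamma\Delta^{-3/2}\sqrt{\E[f^2]}$. The Cauchy--Schwarz inequality in $\sigma$ completes the proof.
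\end{proof}

\subsection{A Large Correlation}

In the matching game, $d+|C\cap B|$ will be the number of correct answers. We need the correlation of $h$ with its reciprocal. Define
\begin{equation}\label{eq:kappa}
\kappa_s=\frac{\Delta^{3/2}}{\binom mb}\sum_{j=0}^{b-s}
\frac{\binom{b-s}{j}\binom{m-b-s}{b-s-j}}{(d+j+s)\binom{d+j+s-1}{s}}.
\end{equation}

\begin{lemma}\label{lem:corr}
$\displaystyle \E\left[\frac{h(C,B)}{d+|C\cap B|}\right]=(-1)^s\beta\kappa_s$.
\end{lemma}

\begin{proof}
Fix $P$. With probability $\gamma^2$, each of $C$ and $B$ contains exactly one element of every pair. Otherwise $\varphi_P(C)\varphi_P(B)=0$. Condition on the first event. Let $i$ be the number of pairs in which $C$ and $B$ contain the same element, and let $J$ be the size of their intersection outside $P$. Then $i$ is binomial with parameters $(s,1/2)$ and is independent of $J$, and
\[
\varphi_P(C)\varphi_P(B)=(-1)^{s-i},\qquad |C\cap B|=J+i.
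\]
For $y>0$, we have the partial fraction expansion
\[
\sum_{i=0}^s\binom si\frac{(-1)^i}{y+i}=\frac{s!}{y(y+1)\cdots(y+s)}.
\]
Taking $y=d+J$ shows that the expectation in the lemma equals
\[
(-1)^s\,\frac{\gamma^2}{2^{s}}\;\E\left[\frac{1}{(d+J+s)\binom{d+J+s-1}{s}}\right].
\]
Outside $P$, the two sets are independent uniform $(b-s)$-subsets of a set of size $m-2s$. Hence
\[
\Pr[J=j]=\binom{b-s}{j}\binom{m-b-s}{b-s-j}\Big/\binom{m-2s}{b-s}.
\]
Substituting this and the value of $\gamma 2^{-s}$ gives the claim.
\end{proof}

All terms in \eqref{eq:kappa} are positive, so a single term gives a lower bound. The next lemma, proved in Appendix \ref{app:level}, uses a level close to the smaller root of $s(m-s)=b^2$.

\begin{lemma}\label{lem:level}
With $n=m+1$, some $s\in\{0,\dots,b\}$ satisfies $\kappa_s^2\ge\Lambda(n,2b)\,n^{-O(1)}$.
\end{lemma}

\section{Bipartite Matching}\label{sec:bip}

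We begin with the construction and then use the kernels to show that it is optimal.

\subsection{Upper Bound}

\begin{theorem}\label{thm:upper}
$D(n,\ell)\le\log\Lambda(n,\ell)+O(\log n)$.
\end{theorem}

We rely on one published construction.

\begin{proposition}[Ajtai, Koml\'os and Szemer\'edi \cite{AKS}]\label{prop:AKS}
For all $1\le t\le n$, the function that is $1$ when at least $t$ of $n$ inputs are $1$ has a monotone formula of depth $O(\log n)$.
\end{proposition}

Write $\Gamma(A)$ for the set of neighbors of a vertex set $A$. Membership in $\Gamma(A)$ is an OR of edge variables. By Proposition \ref{prop:AKS}, a test of the form $|\Gamma(A)|\ge t$ therefore has monotone depth $O(\log n)$.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $0\le i\le\lfloor\ell/2\rfloor$. A random $(i+1)$-subset of $[n]$ lies inside a given set of size $n-\ell+i$ with probability $p_i=\binom{n-\ell+i}{i+1}/\binom n{i+1}$. The product $(n-i)!\,(n-\ell+i)!$ is smallest at $i=\lfloor\ell/2\rfloor$, so
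\[
\frac1{p_i}=\frac{n-i}{n-\ell}\cdot\frac{n!\,(n-\ell)!}{(n-i)!\,(n-\ell+i)!}\le n\Lambda(n,\ell).
\]
Draw $\lceil n/p_i\rceil$ such subsets independently. The probability that some set of size $n-\ell+i$ contains none of them is at most $2^ne^{-n}<1$. Fix a family $\mathcal F_i$ for which this does not happen.

Our formula is the AND of the tests $|\Gamma(A)|\ge|A|$ over all $i$ and all $A\in\mathcal F_i$, with $A$ placed on either side of the graph. There are $O(n^3\Lambda(n,\ell))$ tests, which gives the stated depth. A graph with a perfect matching passes all of them.

Suppose $\nu(G)\le\ell$. By K\H{o}nig's theorem, $G$ has a vertex cover of size at most $\ell$, which we enlarge to size exactly $\ell$. One side contains $i\le\lfloor\ell/2\rfloor$ vertices of the cover. The other side has $n-\ell+i$ vertices outside the cover, and they include some $A\in\mathcal F_i$. All neighbors of $A$ lie in the cover, so $|\Gamma(A)|\le i<|A|$ and the formula rejects.
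\end{proof}

\subsection{A Matching Lower Bound}\label{sec:lower}

Take $\ell=2b<n$ and $m=n-1$, so that $d=n-2b$. We form a matrix as follows.
\begin{itemize}
\item A row is a pair $(C,B)$, where $C$ is a set of $b$ left vertices and $B$ is a set of $b$ right vertices. It stands for the graph $G_{C,B}$ of all edges that meet $C\cup B$. This graph has $\nu(G_{C,B})\le2b$.
\item A column is a permutation $\pi$ of $[n]$. It stands for the perfect matching $\{(u,\pi(u)):u\in[n]\}$.
\end{itemize}
For an edge $e=(u,v)$, define the rectangle
\[
R_e=\{(C,B):u\notin C,\ v\notin B\}\times\{\pi:\pi(u)=v\}.
\]
It consists of the entries at which $e$ is present in the column graph and absent from the row graph. Each $R_e$ has $Q=\binom mb^2m!$ entries. The next lemma is the standard link between formulas and rectangles \cite{KW,Raz90}.

\begin{lemma}\label{lem:partition}
If a monotone formula of size $r$ rejects all rows and accepts all columns, then the matrix can be partitioned into at most $r$ rectangles, each contained in some $R_e$.
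\end{lemma}

\begin{proof}
Assign to each node a rectangle whose rows it rejects and whose columns it accepts, starting with the whole matrix at the root. At an OR gate, give the first child the columns it accepts and the second child the remaining columns. At an AND gate, give the first child the rows it rejects and the second child the remaining rows. The rectangles at the leaves partition the matrix, and the rectangle at a leaf labeled $e$ lies in $R_e$.
\end{proof}

Fix a level $s$ and give each entry the weight
\[
w(C,B,\pi)=\eta\big(|\pi(C)\cap B|\big).
\]
Note that $\eta$ is defined using a ground set of size $m=n-1$, although the matrix has $n$ vertices on each side. This makes the restriction of $w$ to each $R_e$ exactly the matrix of Lemma \ref{lem:norm}.

\begin{lemma}\label{lem:weights}
The weights have the following two properties.
\begin{enumerate}
\item The sum of $w$ over the whole matrix has absolute value $n^2Q\beta\kappa_s$.
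\item If $f$ is supported on the rows of some $R_e$ and $g$ is supported on its columns, then, with both sums taken over all entries,
\[
\Big|\sum w f g\Big|\le\beta\sqrt{Q}\,\Big(\sum f^2g^2\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=(u,v)$, and identify each of $[n]\setminus\{u\}$ and $[n]\setminus\{v\}$ with $[m]$. The rows of $R_e$ become all pairs of $b$-subsets of $[m]$. Its columns become all permutations $\sigma$ of $[m]$. On $R_e$ the weight is $h(\sigma(C),B)$. The second property is thus Lemma \ref{lem:norm}, multiplied by $Q$.

The entry $(C,B,\pi)$ lies in one rectangle $R_e$ for each $u\notin C\cup\pi^{-1}(B)$. The number of these rectangles is therefore
\begin{equation}\label{eq:mult}
d+|\pi(C)\cap B|.
\end{equation}
Consequently,
\[
\sum w=\sum_e\sum_{R_e}\frac{w(C,B,\pi)}{d+|\pi(C)\cap B|}
=n^2Q\;\E\left[\frac{h(\sigma(C),B)}{d+|\sigma(C)\cap B|}\right].
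\]
The pair $(\sigma(C),B)$ has the same law as $(C,B)$, so Lemma \ref{lem:corr} gives the first property.
\end{proof}

\begin{theorem}\label{thm:lower}
If $2b<n$, then $L(n,2b)\ge d\,n^2\kappa_s^2$ for every $0\le s\le b$.
\end{theorem}

\begin{proof}
Let $T_1,\dots,T_r$ be a partition as in Lemma \ref{lem:partition}. By \eqref{eq:mult}, every entry lies in at least $d$ of the $n^2$ rectangles $R_e$. Hence the matrix has at most $n^2Q/d$ entries. We obtain
\begin{align}
n^2Q\beta\kappa_s&\le\sum_{i=1}^r\Big|\sum_{T_i}w\Big|\label{eq:c1}\\
&\le\beta\sqrt Q\sum_{i=1}^r\sqrt{|T_i|}\label{eq:c2}\\
&\le\beta\sqrt Q\,\sqrt{r\,n^2Q/d}.\label{eq:c3}
\end{align}
The reasons for these steps are:
\begin{itemize}
\item \eqref{eq:c1} is the first part of Lemma \ref{lem:weights}, together with the triangle inequality.
\item \eqref{eq:c2} is the second part of that lemma, applied to the indicators of the rows and columns of $T_i$.
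\item \eqref{eq:c3} is the Cauchy--Schwarz inequality, using that the $T_i$ are disjoint.
\end{itemize}
Since $\beta>0$, we may cancel it and square to get $r\ge dn^2\kappa_s^2$.
\end{proof}

The two bounds together give our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for all $n\ge2$ and $0\le\ell<n$,
\[
n^{-c}\Lambda(n,\ell)\;\le\; L(n,\ell)\;\le\;2^{D(n,\ell)}\;\le\; n^{c}\Lambda(n,\ell).
\]
\end{theorem}

\begin{proof}
The last inequality is Theorem \ref{thm:upper}, and the middle one holds because a formula of depth $D$ has size at most $2^D$. For even $\ell$, the first inequality follows from Theorem \ref{thm:lower} and Lemma \ref{lem:level}. For $\ell=2b+1$, use $L(n,2b+1)\ge L(n,2b)$ and
\[
\frac{\Lambda(n,2b+1)}{\Lambda(n,2b)}=\frac{n-b}{n-2b}\le n.\qedhere
\]
\end{proof}

\subsection{A Lower Bound for a Stronger Model}

A \emph{monotone switching network} is an undirected multigraph with a source and a sink, whose links are labeled by variables. It accepts an input if the links whose variables equal $1$ connect the source to the sink. Its size is its number of links. A formula is a series-parallel network of the same size. Our weights also apply to general networks, at the cost of a square root.

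\begin{theorem}\label{thm:network}
A monotone switching network on subgraphs of $K_{n,n}$ that accepts when $\nu(G)=n$ and rejects when $\nu(G)\le\ell$ has size at least $\sqrt{\Lambda(n,\ell)}\,n^{-O(1)}$.
\end{theorem}

\begin{proof}
As before, we may assume $\ell=2b$. We use the familiar pairing of paths with cuts (see \cite{KW93}). Orient the links arbitrarily, and let link $i$, for $1\le i\le r$, go from $a_i$ to $a_i'$ and have label $e_i$.

For each column $\pi$, choose a simple accepting path. Let $g_i(\pi)$ be $1$ or $-1$ if the path crosses link $i$ forward or backward, and $0$ if it does not use the link. For each row $(C,B)$, let $S$ be the set of nodes reachable from the source on input $G_{C,B}$, and put $f_i(C,B)=\mathbf 1_S(a_i)-\mathbf 1_S(a_i')$.

The path starts in $S$ and ends outside it, so $\sum_i f_ig_i=1$ at every entry. Moreover, $f_i$ and $g_i$ are bounded by $1$ in absolute value and are supported on the rows and columns of $R_{e_i}$, respectively. Lemma \ref{lem:weights} now gives $n^2Q\beta\kappa_s\le r\beta Q$. The claim follows from Lemma \ref{lem:level}.
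\end{proof}

\subsection{An Example: Perfect Matching}

For $\ell=n-1$, formula \eqref{eq:Lambda} gives $\Lambda=\Theta(2^n/n^{3/2})$.

\begin{corollary}
Bipartite perfect matching on $n+n$ vertices has monotone formula size $2^nn^{\pm O(1)}$ and monotone depth $n\pm O(\log n)$.
\end{corollary}

In this case the appendix is not needed. Let $n=2b+1$ and $s=b$. Then $d=1$ and $\Delta=\binom{2b}b/(b+1)$, and the sum in \eqref{eq:kappa} has the single term $1/(b+1)$. Theorem \ref{thm:lower} yields
\[
L(n,n-1)\ge\frac{n^2}{(b+1)^5}\binom{2b}{b}=\Omega\big(2^n/n^{7/2}\big).
\]
For even $n$, fix one edge to be present and delete all other edges at its endpoints. This reduces the problem to the odd case.

\subsection{An Example: Approximation within a Fixed Factor}

Let $\ell=\lfloor\alpha n\rfloor$ with $0<\alpha<1$ fixed. Stirling's formula and Theorem \ref{thm:main} give
\[
\lim_{n\to\infty}\frac{\log L(n,\ell)}n=\lim_{n\to\infty}\frac{D(n,\ell)}n
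=(1-\alpha)\log(1-\alpha)-(2-\alpha)\log\Big(1-\frac\alpha2\Big).
\]
This limit tends to $1$ as $\alpha\to1$, equals $0.1225\ldots$ at $\alpha=1/2$, and is asymptotic to $\alpha^2/(4\ln2)$ as $\alpha\to0$. It is positive throughout, so every constant-factor approximation requires linear depth.

\section{Relationship to the General Matching Problem}\label{sec:general}

We now allow arbitrary graphs and arbitrary thresholds. Here we determine the exponent up to a constant factor.

\begin{theorem}\label{thm:general}
Let $N\ge3$ and $0\le\ell<k\le N/2$. Consider monotone formulas on $N$-vertex graphs that accept when $\nu(G)\ge k$ and reject when $\nu(G)\le\ell$. Their minimum depth, and the logarithm of their minimum size, are both
\[
\Theta\big(\ell^2/k+\log N\big).
\]
\end{theorem}

\begin{proof}
\emph{Lower bound.} The formula accepts every matching of size $k$ and rejects the empty graph. So its variables meet every such matching. A uniformly random matching of size $k$ contains a given edge with probability $k/\binom N2\le1/(N-1)$. Hence the size is at least $N-1$. This settles $k=1$.

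For $k\ge2$, restrict the input to a copy of $K_{k,k}$. With $b=\lfloor\ell/2\rfloor$ and $b'=\lceil\ell/2\rceil$,
\[
\Lambda(k,\ell)=\prod_{i=0}^{b-1}\frac{k-i}{k-b'-i}\ge\Big(1-\frac{b'}k\Big)^{-b}\ge e^{\lfloor\ell^2/4\rfloor/k}.
\]
By Theorem \ref{thm:main}, the logarithm of the size is at least $\ell^2/(4k)-O(\log N)$. It is also at least $\log(N-1)$. A fixed convex combination of these two bounds is $\Omega(\ell^2/k+\log N)$.

\emph{Upper bound when $k<100(\ell+\ln N)$.} In this case $k=O(\ell^2/k+\log N)$, as one sees by treating $\ell\ge\ln N$ and $\ell<\ln N$ separately. It therefore suffices to decide $\nu(G)\ge k$ in depth $O(k+\log N)$.

A set of $2q$ vertices, with $q\ge 2$, has a perfect matching exactly when it splits into sets of sizes $2\lfloor q/2\rfloor$ and $2\lceil q/2\rceil$ that both have one. An OR over the splits followed by an AND has depth at most $2q+1$. By recursion, perfect matching on $2k$ vertices has depth $O(k)$.

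We reduce to this problem by color-coding \cite{AYZ}. A random map $[N]\to[2k]$ is bijective on a given $2k$-set with probability at least $e^{-2k}$. By a union bound, some family of $\lceil Ne^{2k}\rceil$ maps contains a bijection for every $2k$-set. For each map, join two distinct colors if $G$ has an edge between their classes. Then $\nu(G)\ge k$ exactly when one of these graphs on $[2k]$ has a perfect matching. The total depth is $O(k+\log N)$.

\emph{Upper bound when $k\ge100(\ell+\ln N)$.} Put
\[
\theta=\frac{16(\ell+\ln N)}{k}\le0.16,\qquad t=\lceil Ne^{4\theta\ell}\rceil\le2Ne^{\ell}.
\]
Draw a family of $t$ independent vertex sets, each containing every vertex independently with probability $\theta$. Call the family \emph{sound} if every set of at most $2\ell$ vertices is disjoint from one of its members. Call it \emph{good} for a $2k$-set $W$ if every member contains more than $2\ell$ vertices of $W$.

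A member avoids a given set of at most $2\ell$ vertices with probability at least $(1-\theta)^{2\ell}\ge e^{-4\theta\ell}$. So the family fails to be sound with probability at most $2^Ne^{-N}\le1/4$; note that $N\ge200$ in this case. The intersection of a member with $W$ has expected size $32(\ell+\ln N)$. By the Chernoff bound, it has size at most $2\ell$ with probability at most $e^{-4\ell}N^{-4}$. So the family fails to be good for $W$ with probability at most $te^{-4\ell}N^{-4}\le1/4$.

Draw $N+1$ families independently. Since there are at most $2^N$ sets $W$, with positive probability every $W$ has a family that is both sound and good for it. Fix such a choice, and use the formula
\[
\bigvee_{\mathcal F\text{ sound}}\ \bigwedge_{A\in\mathcal F}\big[\,|\Gamma(A)|>2\ell\,\big].
\]
If $G$ has a matching of size $k$ with vertex set $W$, then every test in a family that is good for $W$ passes. If $\nu(G)\le\ell$, the endpoints of a maximal matching form a vertex cover of size at most $2\ell$. Every sound family has a member $A$ disjoint from this cover, and $|\Gamma(A)|\le2\ell$ for that member. The formula is thus correct. Its depth is $\log t+O(\log N)=O(\ell^2/k+\log N)$.
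\end{proof}

For $K\ge1$, an \emph{approximation of $\nu$ within a factor $K$} consists of one formula for each $1\le k\le N/2$, which accepts when $\nu(G)\ge k$ and rejects when $\nu(G)<k/K$.

\begin{corollary}
Approximating $\nu$ within a factor $K$ on $N$-vertex graphs has monotone depth $\Theta(N/K^2+\log N)$ and monotone formula size $2^{\Theta(N/K^2+\log N)}$. Polynomial size is possible if and only if $K=\Omega(\sqrt{N/\log N})$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:general} with $\ell=\lceil k/K\rceil-1$. Then $k/K^2-2\le\ell^2/k\le k/K^2$, and $k$ ranges up to $\lfloor N/2\rfloor$.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}

For bipartite graphs, a monotone formula can do essentially no better than check a covering family of Hall's conditions. For non-bipartite graphs we have not determined the constant in the exponent. Theorem \ref{thm:main} gives the lower bound $2^{N/2}N^{-O(1)}$ for perfect matching on an even number $N$ of vertices, and we do not know whether odd components force a larger exponent.

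Our bounds for switching networks leave a factor of two in the exponent, because the terms in the proof of Theorem \ref{thm:network} need not have disjoint supports. For monotone circuits the argument does not give a size bound comparable to $\Lambda(n,\ell)$. It would be interesting to know whether $2^{\Omega(\ell^2/n)}$ gates are necessary.

\appendix

\section{Choosing the Level}\label{app:level}

\begin{proof}[Proof of Lemma \ref{lem:level}]
For real $p,q\ge0$, put
\[
\Phi(p,q)=(p+q)\log(p+q)-p\log p-q\log q,
\]
with $0\log0=0$. This function is continuous and homogeneous of degree one. Suppose $p',q'$ are nonnegative integers with $p'+q'\le n$, $|p-p'|\le2$ and $|q-q'|\le2$. Then
\begin{equation}\label{eq:stirling}
\log\binom{p'+q'}{p'}=\Phi(p,q)\pm O(\log n).
\end{equation}
This follows from Stirling's formula, since $u\log u$ changes by $O(\log n)$ when $u\in[0,n+4]$ moves by at most $4$.

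As $b/m\le1/2$, we can choose $x\in[0,1]$ with $x/(1+x^2)=b/m$. Put
\[
y=1-x,\qquad z=1-xy,\qquad \omega=1+x^2,\qquad M=m/\omega.
\]
Expanding the products verifies the identities
\begin{equation}\label{eq:ids}
x+z=\omega,\qquad x+y^2=z,\qquad xz+y\omega=1,\qquad x^2+y^2\omega=z^2.
\end{equation}
Thus $m=M\omega$, $b=Mx$, $m-b=Mz$ and $d-1=m-2b=My^2$. We choose
\[
s=\lfloor Mx^2\rfloor,\qquad j=\lfloor Mx^2y^2\rfloor.
\]
These are admissible, because $s\le Mx=b$ and $j\le Mxy\le b-s$.

Keep only the term $j$ in \eqref{eq:kappa}. We have $d+j+s\le n$ and
\[
\Delta=\binom ms\frac{m-2s+1}{m-s+1}\ge\frac1n\binom ms.
\]
Also $\Lambda(n,2b)\le\binom mb/\binom{m-b}b$, because every factor of $\prod_{i<b}(n-i)/(n-b-i)$ is nonincreasing in $n$. Therefore
\begin{equation}\label{eq:ratio}
\frac{\kappa_s^2}{\Lambda(n,2b)}\ge n^{-5}\,
\frac{\binom ms^3\binom{b-s}j^2\binom{m-b-s}{b-s-j}^2\binom{m-b}b}{\binom mb^3\binom{d+j+s-1}{s}^2}.
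\end{equation}
By \eqref{eq:stirling}, the logarithm of each binomial coefficient in \eqref{eq:ratio} is $M\Phi(p,q)\pm O(\log n)$, with $(p,q)$ as listed below. For $0<x<1$, the last four columns express $\Phi(p,q)$ as a combination of $\log x$, $\log y$, $\log z$ and $\log\omega$, using \eqref{eq:ids} and $xy+z=1$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|r|c|cccc}
\text{binomial}&\text{power}&(p,q)&\log x&\log y&\log z&\log\omega\\\hline
\binom ms&3&(x^2,\,1)&-2x^2&0&0&\omega\\
\binom{b-s}j&2&(x^2y^2,\,xyz)&-x^2y^2&-x^2y^2&-xyz&0\\
\binom{m-b-s}{b-s-j}&2&(xyz,\,y^2\omega)&-xyz&-y^2\omega&-xyz&-y^2\omega\\
\binom{m-b}b&1&(x,\,y^2)&-x&-2y^2&z&0\\
\binom mb&-3&(x,\,z)&-x&0&-z&\omega\\
\binom{d+j+s-1}s&-2&(x^2,\,y^2\omega)&-2x^2&-2y^2\omega&2z^2&-y^2\omega
\end{array}
\]
Weighted by the powers, the four columns sum to
\begin{align*}
\log x:&\quad 2x-2x^2-2xy(xy+z)=0,\\
\log y:&\quad 2y^2(\omega-1-x^2)=0,\\
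\log z:&\quad 4z(1-xy-z)=0,\\
\log\omega:&\quad 3\omega-2y^2\omega-3\omega+2y^2\omega=0.
\end{align*}
The weighted sum of the six values $\Phi(p,q)$ therefore vanishes for $0<x<1$, and by continuity also for $x=0$ and $x=1$. Hence the fraction in \eqref{eq:ratio} is $n^{\pm O(1)}$, which proves the lemma.
\end{proof}

\end{document}
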